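# Factorial values of polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a polynomial of degree at least 2 with rational coefficients. We prove that $n!$ is a value of $P$ at a rational point for only $O((\log N)^3)$ integers $n\le N$, and for only $O(\log\log N)$ of them if $P$ has an irrational root. The best earlier bound for general $P$ was $O(N^{33/34})$. As an application, an irreducible polynomial $\Phi(T,X)$ remains irreducible at $T=n!$ for all but $O((\log N)^3)$ integers $n\le N$. The conjectured finiteness of these sets is not proved.

Bibliography: 18 titles.

## 1. Introduction

A solution of the equation $P(x)=n!$ distributes the prime powers dividing $n!$ among the roots of $P$. We shall compare the distributions that belong to different solutions. Two examples show what can be gained.

**Example 1.** Let $x(x+1)=n!$ and $y(y+1)=n'!$ with $n<n'$. Each prime power dividing $n!$ divides one of $x,x+1$ and one of $y,y+1$. When the two choices agree, it divides $x-y$. Among many solutions, some pair agrees on prime powers whose product is about $\sqrt{n!}$, whereas $|x-y|$ is at most about $\sqrt{n'!}$. So a small excess of agreement gives a contradiction when $n'$ is close to $n$.

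**Example 2.** Let $P(x)=(x^2-13)(x^2-17)(x^2-221)$. In a large solution, the factor $x^2-13$ takes one third of $\log n!$. It can use only half of the primes, and this half does not depend on $n$. Among many solutions, the values of this factor must therefore overlap on about $2/9$ of the total, while independent choices would give $1/9$.

**Definition 1.** For $P\in\mathbb Q[X]$ of degree $d\ge2$, put
$$
\mathcal S=\{n\ge1:\ P(x)=n!\ \text{for some }x\in\mathbb Q\},\qquad R_P(N)=\#(\mathcal S\cap[1,N]).
$$

Choose $s\ge1$ with $sP\in\mathbb Z[X]$, and let $a$ be the leading coefficient of $sP$. Then $F(X)=a^{d-1}sP(X/a)$ is monic with integer coefficients. For each $n\in\mathcal S$ we can thus fix an *integer* $x_n$ with
$$
F(x_n)=c\cdot n!,\qquad c=a^{d-1}s. \tag{1}
$$
The numbers $x_n$ are distinct, and
$$
\log\max(1,|x_n|)=\frac1d\log n!+O(1). \tag{2}
$$
In §§1–5, implied constants and the meaning of "large $m$" depend only on $P$. The symbol $o(1)$ refers to $m\to\infty$ and is uniform in the solutions considered.

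Write
$$
F(X)=\prod_{k=1}^r(X-\alpha_k)^{e_k},\qquad e_1+\dots+e_r=d,
$$
with distinct algebraic integers $\alpha_k$. Let $\Delta$ be a positive integer divisible by each of the algebraic integers $\prod_{l\ne k}(\alpha_k-\alpha_l)^{e_l}$. For every prime $p$, fix an extension of the valuation $v_p$ to $\overline{\mathbb Q}$.

**Definition 2.** For $n\in\mathcal S$ and a prime $p$, let $\kappa_n(p)$ be the least index $k$ for which $v_p(x_n-\alpha_k)$ is maximal.

**Lemma 1.** *If $k=\kappa_n(p)$, then*
$$
e_k\,v_p(x_n-\alpha_k)\ge v_p(n!)-v_p(\Delta). \tag{3}
$$
*If $p\nmid\Delta$, then also $v_p(x_n-\alpha_l)=0$ for all $l\ne k$.*

*Proof.* For $l\ne k$, maximality gives $0\le v_p(x_n-\alpha_l)\le v_p(\alpha_k-\alpha_l)$. Hence
$$
\sum_{l\ne k}e_l\,v_p(x_n-\alpha_l)\le v_p(\Delta).
$$
By (1), the sum over all $l$ is at least $v_p(n!)$. Both assertions follow. ∎

Legendre's formula gives
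$$
\frac np-1\le v_p(n!)\le\frac n{p-1}. \tag{4}
$$
Thus the valuations of different factorials are nearly proportional, and one measure on the primes serves for all of them.

**Definition 3.** For an integer $m\ge2$ and a set $A$ of primes, put
$$
\mu_m(A)=\frac1{\log m}\sum_{p\in A,\ p\le m}\Bigl(\frac1p-\frac1m\Bigr)\log p .
$$

**Lemma 2.** *If $A$ has natural density $\delta$ among the primes, then $\mu_m(A)=\delta+o(1)$. For $n\ge m$ and every prime $p$,*
$$
v_p(n!)\log p\ge n\log m\cdot\mu_m(\{p\}). \tag{5}
$$

*Proof.* We have $\sum_{p\le m}\log p=O(m)$. Partial summation gives $\sum_{p\in A,\,p\le m}(\log p)/p=(\delta+o(1))\log m$, which proves the first assertion. The second follows from (4), since $n/p-1\ge n(1/p-1/m)$. ∎

## 2. History of the problem

It is conjectured that $\mathcal S$ is finite for every $P$ of degree at least 2. Luca [1] deduced this from the $abc$ conjecture.

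Unconditional finiteness is known for special polynomials. Erdős and Obláth [2] and Pollack and Shapiro [3] treated $x^d-1$ with $d\ge3$. Berend and Harmse [4] obtained several criteria, one of which applies when a factor of $P$ has too few prime divisors to supply its share of $n!$; see also Ma [5]. The polynomial of Example 2 passes this test: each quadratic factor needs $1/3$ and has $1/2$ available, and each pair needs $2/3$ and has $3/4$.

The case $P=x^2-1$ is the problem of Brocard and Ramanujan. Its solution was announced in 2026 by Berish and by Tariolle (see [6], [7]), and two variants are treated in [8]. For this polynomial our bound is therefore superseded. The proof in [7] rests on a height inequality for two consecutive integers, which we do not use. That inequality may well extend to other polynomials with two rational roots. We know of no version for irrational roots.

For general $P$, Berend and Osgood [9] proved $R_P(N)=o(N)$, answering a question of Erdős. Bui, Pratt and Zaharescu [10] improved this to
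$$
R_P(N)=O(N^{33/34}),
$$
which is the best bound known to us. Both proofs use rational approximations to values of algebraic functions.

In this paper we prove
$$
R_P(N)\le20d^4(\log N)^3+O_P(1)
$$
for every $P$ (Theorem 1), and
$$
R_P(N)\le C(d)\log\log N+O_P(1)
$$
when $P$ has an irrational root (Theorem 2). These results fall short of the finiteness conjecture.

The tools are classical. The product of differences in §3 goes back to work on divisors in residue classes, lattice points on arcs and small roots of congruences [11]–[13]. It plays the role of Mumford's gap principle [14]. In §5 we use the Thue–Siegel method with $p$-adic approximations, as in Ridout [15]. Using the density of prime divisors of a factor of $P$ is an idea from [2] and [4], where it is applied to a single solution. Here it forces a correlation between two solutions. We exploit that correlation at all primes up to $m$ at once, with no fixed finite set of places.

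## 3. Solutions in short intervals

Let $m\le m'$ be positive integers, and let $I\subset\mathcal S\cap[m,m']$ have $K\ge2$ elements. Put
$$
K_k(p)=\#\{n\in I:\kappa_n(p)=k\},\qquad E_p=\sum_{k=1}^r\frac{K_k(p)\,(K_k(p)-1)}{e_k}.
$$
Suppose that the sum of the $e_k$ over the indices with $K_k(p)>0$ is at most $\rho$. The Cauchy–Schwarz inequality then gives
$$
E_p\ge\frac{K^2}{\rho}-K. \tag{6}
$$
One may always take $\rho=d$.

**Lemma 3.** *There is a constant $C_0$, depending only on $P$, such that*
$$
\sum_pE_p\,v_p(m!)\log p\le K(K-1)\Bigl(\frac1d\log m'!+C_0\Bigr). \tag{7}
$$

*Proof.* Let $V=\prod(x_n-x_{n'})$, the product being over ordered pairs of distinct elements of $I$. This is a nonzero integer. By (2),
$$
\log|V|\le K(K-1)\Bigl(\frac1d\log m'!+O(1)\Bigr).
$$
If $\kappa_n(p)=\kappa_{n'}(p)=k$, then (3) gives
$$
v_p(x_n-x_{n'})\ge\frac{v_p(m!)-v_p(\Delta)}{e_k}.
$$
Hence $v_p(V)\ge E_p\,(v_p(m!)-v_p(\Delta))$. Multiply by $\log p$, sum over $p$, and use $E_p\le K(K-1)$ to bound the terms involving $\Delta$. ∎

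If we insert (6) with $\rho=d$ in (7), the main terms on the two sides coincide. The excess that we need comes from the prime 2.

**Lemma 4.** *For large $m$, the interval $[m,\ m+m/(4d\log m)]$ contains at most $4d^3\log m$ elements of $\mathcal S$.*

*Proof.* If $r=1$, then $c\cdot n!$ is a $d$th power for $n\in\mathcal S$. This is impossible for large $n$, because a prime in $(n/2,n]$ divides $c\cdot n!$ exactly once. So assume $r\ge2$, and hence $e_k\le d-1$ for all $k$.

Let $m'$ be the largest integer in the interval. Among the elements of $\mathcal S\cap[m,m']$, choose a largest subset $I$ on which $\kappa_n(2)$ is constant. It suffices to prove that $K=\#I\le4d^2\log m$, and we may assume $K\ge2$. We have
$$
E_2\ge\frac{K(K-1)}{d-1}\ge K(K-1)\Bigl(\frac1d+\frac1{d^2}\Bigr),
\qquad
E_p\ge\frac{K(K-1)}d-K\quad(p>2).
$$
Substituting in (7) and dividing by $K$, we obtain
$$
(K-1)\Bigl(\frac{v_2(m!)\log2}{d^2}-\frac1d\log\frac{m'!}{m!}-C_0\Bigr)\le\log m!.
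$$
Now $v_2(m!)=(1+o(1))m$ and $\log(m'!/m!)\le(1+o(1))m/(4d)$. The expression in large parentheses is therefore at least
$$
\Bigl(\log2-\frac14-o(1)\Bigr)\frac m{d^2}\ge\frac m{3d^2}.
$$
Since $\log m!\le m\log m$, we get $K\le1+3d^2\log m\le4d^2\log m$. ∎

**Theorem 1.** *For every $P\in\mathbb Q[X]$ of degree $d\ge2$,*
$$
R_P(N)\le20d^4(\log N)^3+O_P(1).
$$

*Proof.* Let Lemma 4 hold for $m\ge m_0$, where $m_0\ge3$. Let $m_1$ be the least element of $\mathcal S\cap[m_0,N]$. Let $m_{j+1}$ be the least element of this set exceeding $m_j+m_j/(4d\log m_j)$, as long as one exists. Then
$$
\log m_{j+1}-\log m_j\ge\frac1{5d\log N},
$$
so there are at most $5d(\log N)^2$ numbers $m_j$. The corresponding intervals of Lemma 4 cover $\mathcal S\cap[m_0,N]$, and each contains at most $4d^3\log N$ elements of $\mathcal S$. ∎

## 4. Polynomials with an irrational root

In this section and the next, $F$ has a monic irreducible factor $Q\in\mathbb Z[X]$ of degree at least 2. Let $e$ be its multiplicity, and put
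$$
\theta=\frac{e\deg Q}d,\qquad \nu=\frac1{d!},\qquad \beta=\frac{\theta^2\nu}4,\qquad \eta=\frac{\beta^2}8 .
$$
In particular $0<\beta\le1/8$.

Let $\mathcal N$ be the set of primes modulo which $Q$ has no root. By Jordan's theorem, the Galois group of $Q$ contains an element fixing no root. Chebotarev's theorem then shows that $\mathcal N$ has a natural density, and that this density is at least $\nu$ (see [16]).

**Lemma 5.** *For large $m$, the interval $[m,\ (1+\nu/(2d))m]$ contains at most $3d^2/\nu$ elements of $\mathcal S$.*

*Proof.* Let $m'$ be the largest integer in the interval, let $I=\mathcal S\cap[m,m']$, and assume $K=\#I\ge2$.

Take $p\in\mathcal N$ with $p\le m$ and $p\nmid\Delta$. For $n\in I$ and $k=\kappa_n(p)$, inequality (3) gives $v_p(x_n-\alpha_k)>0$. Since $p\nmid Q(x_n)$, the number $\alpha_k$ is not a root of $Q$. So (6) holds with $\rho=d-1$, and
$$
E_p\ge K^2\Bigl(\frac1d+\frac1{d^2}\Bigr)-K.
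$$
By Lemma 2, these primes contribute at least $(\nu-o(1))\log m!$ to the sum $\sum_pv_p(m!)\log p=\log m!$. For all other primes we use (6) with $\rho=d$.

Finally, $\log m'!\le(1+\nu/(2d)+o(1))\log m!$. Dividing (7) by $\log m!$, we find
$$
K^2\Bigl(\frac1d+\frac{\nu-o(1)}{d^2}\Bigr)-K\le K^2\Bigl(\frac1d+\frac\nu{2d^2}+o(1)\Bigr).
$$
Thus $K\,(\nu/(2d^2)-o(1))\le1$. ∎

We now make the overlap of Example 2 precise. It persists on much longer intervals. For $n\in\mathcal S\cap[m,m^{1+\eta}]$, put
$$
A_n=\{p\le m:\ p\nmid\Delta,\ p\mid Q(x_n)\}.
$$

**Lemma 6.** *For large $m$, among any $K=\lceil1/\beta\rceil$ elements of $\mathcal S\cap[m,m^{1+\eta}]$ there are two distinct ones, $n$ and $n'$, with*
$$
\mu_m(A_n\cap A_{n'})\ge\theta^2+2\beta. \tag{8}
$$

*Proof.* The integer $Q(x_n)^e$ divides $c\cdot n!$. By (2), the logarithm of its absolute value is $\theta\log n!+O(1)$. The upper bound in (4) therefore gives
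$$
\theta\log n!\le n\sum_{p\le n,\ p\mid Q(x_n)}\frac{\log p}{p-1}+O(1).
$$
As $\log n!\ge n\log n-n$ and $n\ge m$, it follows that
$$
\sum_{p\le n,\ p\mid Q(x_n)}\frac{\log p}p\ge\theta\log m-O(1).
$$
The primes dividing $\Delta$ contribute $O(1)$ to this sum. By Mertens' theorem, the primes in $(m,n]$ contribute at most $\eta\log m+O(1)$. Hence
$$
\mu_m(A_n)\ge\theta-\eta-o(1).
$$

Every set $A_n$ lies in the complement of $\mathcal N$. For large $m$ this complement has measure at most $1-\nu+o(1)\le(1+\nu)^{-1}$. Apply the Cauchy–Schwarz inequality to the sum of the indicator functions of our $K$ sets:
$$
\sum_{n,n'}\mu_m(A_n\cap A_{n'})\ge(1+\nu)\Bigl(\sum_n\mu_m(A_n)\Bigr)^2\ge K^2\bigl(\theta^2+4\beta-4\eta-o(1)\bigr).
$$
The diagonal terms total at most $K(1+o(1))$. So some pair $n\ne n'$ satisfies
$$
\mu_m(A_n\cap A_{n'})\ge\theta^2+4\beta-4\eta-\frac1K-o(1).
$$
Since $1/K\le\beta$ and $4\eta\le\beta/2$, this proves (8). ∎

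## 5. Solutions of very different sizes

We show next that (8) is impossible when $n'/n$ is large. We use the divided derivatives
$$
\partial_{ij}=\frac1{i!\,j!}\,\frac{\partial^{i+j}}{\partial X^i\,\partial Y^j},
$$
which map $\mathbb Z[X,Y]$ into itself. For a polynomial $G$, let $\|G\|$ be the largest absolute value of its coefficients. Two standard results are needed.

*Siegel's lemma* [17, Lemma 2.9.1]. A system of $M$ homogeneous linear equations in $U>M$ unknowns, with integer coefficients bounded by $B\ge1$, has a nonzero integer solution with entries bounded by $(UB)^{M/(U-M)}$.

*Roth's lemma* [17, Lemma 6.3.7], for two variables and integer points. Let $0\ne G\in\mathbb Z[X,Y]$ have partial degrees at most $D_1,D_2$, where $D_1,D_2\ge1$. Let $x,y$ be nonzero integers and $0<\sigma\le1/2$. Suppose that
$$
D_2\le\sigma D_1,\qquad\min(D_1\log|x|,\ D_2\log|y|)\ge\sigma^{-1}(\log\|G\|+8D_1). \tag{9}
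$$
Then $\partial_{ij}G(x,y)\ne0$ for some $i,j$ with $i/D_1+j/D_2\le4\sqrt\sigma$.

Our auxiliary polynomial vanishes at all pairs of roots of $F$, and to slightly higher order at pairs of roots of $Q$. Put
$$
\tau=\frac1{d(1+\beta\theta^2+\beta^2)},\qquad
\tau_{kl}=\begin{cases}(1+\beta)\tau&\text{if }Q(\alpha_k)=Q(\alpha_l)=0,\\ \tau&\text{otherwise.}\end{cases}
$$

**Lemma 7.** *There are positive integers $D_0,C_1$, depending only on $P$, with the following property. For all integers $D_1\ge D_2\ge D_0$ there is a nonzero polynomial*
$$
G=\sum_{a/D_1+b/D_2\le1}g_{ab}X^aY^b\in\mathbb Z[X,Y],\qquad\log\|G\|\le C_1D_1,
$$
*such that, for all $k,l$,*
$$
\partial_{ij}G(\alpha_k,\alpha_l)=0\qquad\text{whenever}\qquad\frac i{e_kD_1}+\frac j{e_lD_2}<\tau_{kl}. \tag{10}
$$

*Proof.* The number of unknowns $g_{ab}$ satisfies $D_1D_2/2\le U\le(D_1+1)^2$. For fixed $k,l$, the number of pairs $(i,j)$ in (10) is at most
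$$
\tfrac12\tau_{kl}^2e_ke_lD_1D_2+O(D_1).
$$

The numbers $e_k$, $e_l$ and $\tau_{kl}$ are constant on each Galois orbit of pairs $(\alpha_k,\alpha_l)$. It is thus enough to impose (10) at one pair in each orbit. The degree of $\mathbb Q(\alpha_k,\alpha_l)$ equals the size of the orbit. Expanding in an integral basis of this field turns one condition into that many equations over $\mathbb Z$.

The coefficients of these equations are the coordinates of the algebraic integers $\binom ai\binom bj\alpha_k^{a-i}\alpha_l^{b-j}$, so they are bounded by $\exp(O(D_1))$. The total number of equations is
$$
M\le\tfrac12\,\omega D_1D_2+O(D_1),
$$
where
$$
\omega=\sum_{k,l}\tau_{kl}^2e_ke_l=\frac{1+(2\beta+\beta^2)\theta^2}{(1+\beta\theta^2+\beta^2)^2}\le\frac{1+2\beta\theta^2+\beta^2}{1+2\beta\theta^2+2\beta^2}<1 .
$$
If $D_0$ is large enough, then $M\le\frac{1+\omega}2U$. Siegel's lemma now gives $G$. ∎

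Put $\sigma=\bigl(\beta^2/(32d)\bigr)^2$.

**Lemma 8.** *Let $m$ be large, and let $n,n'\in\mathcal S\cap[m,m^{1+\eta}]$ satisfy $n'\ge2n/\sigma$. Then (8) does not hold.*

*Proof.* Put $h=\log|x_n|$ and $h'=\log|x_{n'}|$. The function $(\log n!)/n$ is increasing, so (2) gives $h'\ge h/\sigma$ for large $m$. By (2) and Stirling's formula we also have
$$
h\le\frac{1+\eta}d\,n\log m,\qquad h'\le\frac{1+\eta}d\,n'\log m. \tag{11}
$$
Choose
$$
D_2=D_0,\qquad T=D_2h',\qquad D_1=\lceil T/h\rceil .
$$
Then
$$
D_2\le\sigma D_1,\qquad T\le D_1h\le(1+\sigma)T,\qquad D_1=o(T).
$$
Let $G$ be the polynomial of Lemma 7. Conditions (9) hold at the point $(x_n,x_{n'})$ for large $m$. Roth's lemma gives $i_0,j_0$ with $i_0/D_1+j_0/D_2\le4\sqrt\sigma$ such that
$$
W=\partial_{i_0j_0}G(x_n,x_{n'})
$$
is a nonzero integer.

We first bound $W$ from above. Each monomial $X^aY^b$ of $G$ satisfies $ah+bh'\le\max(D_1h,D_2h')\le(1+\sigma)T$. The coefficients of $\partial_{i_0j_0}G$, and their number, are at most $\exp(O(D_1))$. Hence
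$$
\log|W|\le(1+\sigma+o(1))\,T. \tag{12}
$$

We now bound $W$ from below. Let $p\le m$ with $p\nmid\Delta$, and put $k=\kappa_n(p)$, $l=\kappa_{n'}(p)$. Taylor's formula gives
$$
W=\sum_{i\ge i_0,\ j\ge j_0}\binom i{i_0}\binom j{j_0}\,\partial_{ij}G(\alpha_k,\alpha_l)\,(x_n-\alpha_k)^{i-i_0}(x_{n'}-\alpha_l)^{j-j_0}.
$$
The numbers $\partial_{ij}G(\alpha_k,\alpha_l)$ are algebraic integers. By (10), every nonzero term satisfies
$$
\frac{i-i_0}{e_kD_1}+\frac{j-j_0}{e_lD_2}\ge\tau_{kl}-4\sqrt\sigma. \tag{13}
$$
By (3), its valuation is at least
$$
\frac{i-i_0}{e_kD_1}\,D_1v_p(n!)+\frac{j-j_0}{e_lD_2}\,D_2v_p(n'!).
$$
By (5) and (11), both $D_1v_p(n!)\log p$ and $D_2v_p(n'!)\log p$ are at least $\frac{dT}{1+\eta}\,\mu_m(\{p\})$. Together with (13), this yields
$$
v_p(W)\log p\ge\frac{dT}{1+\eta}\,(\tau_{kl}-4\sqrt\sigma)\,\mu_m(\{p\}). \tag{14}
$$

If $p\in A_n\cap A_{n'}$, the second assertion of Lemma 1 shows that $\alpha_k$ and $\alpha_l$ are roots of $Q$. For such $p$ we have $\tau_{kl}=(1+\beta)\tau$. Suppose that (8) holds, and sum (14) over $p$:
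$$
\log|W|\ge\frac T{1+\eta}\Bigl(d\tau\bigl(1+\beta(\theta^2+2\beta)\bigr)-4d\sqrt\sigma-o(1)\Bigr).
$$
Here
$$
d\tau(1+\beta\theta^2+2\beta^2)=1+\frac{\beta^2}{1+\beta\theta^2+\beta^2}\ge1+\frac{\beta^2}2,
\qquad 4d\sqrt\sigma=\frac{\beta^2}8 .
$$
Comparison with (12) gives
$$
1+\frac38\beta^2\le(1+\eta)(1+\sigma)+o(1)\le1+\frac14\beta^2+o(1),
$$
because $\eta=\beta^2/8$ and $\sigma\le\beta^2/16$. This is false for large $m$. ∎

Lemmas 5, 6 and 8 together give our main result.

**Theorem 2.** *For each $d\ge2$ there is a constant $C(d)$ such that*
$$
R_P(N)\le C(d)\log\log N+O_P(1)\qquad(N\ge3)
$$
*for every $P\in\mathbb Q[X]$ of degree $d$ that has a root outside $\mathbb Q$.*

*Proof.* Let $m$ be large, and put $\Lambda=2/\sigma$. Let $n_1$ be the least element of $\mathcal S\cap[m,m^{1+\eta}]$. Let $n_{j+1}$ be the least element of this set that is at least $\Lambda n_j$, as long as one exists.

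By Lemmas 6 and 8, there are fewer than $\lceil1/\beta\rceil$ numbers $n_j$. The intervals $[n_j,\Lambda n_j)$ cover $\mathcal S\cap[m,m^{1+\eta}]$. The integers in each of them are covered by at most $1+\log\Lambda/\log(1+\nu/(2d))$ intervals of the kind in Lemma 5. Therefore
$$
\#\bigl(\mathcal S\cap[m,m^{1+\eta}]\bigr)\le\Bigl\lceil\frac1\beta\Bigr\rceil\Bigl(1+\frac{\log\Lambda}{\log(1+\nu/(2d))}\Bigr)\frac{3d^2}\nu .
$$
The right-hand side and $\eta$ depend only on $d$ and $\theta$, and $\theta$ takes finitely many values for given $d$. Apart from $O_P(1)$ small ones, the integers up to $N$ are covered by at most $1+\log\log N/\log(1+\eta)$ intervals $[m,m^{1+\eta}]$. The theorem follows. ∎

**Remark.** The proof compares two solutions only when $\log n'/\log n$ is close to 1, so that their factorials give nearly the same weights to the primes. It does not exclude an infinite sequence of solutions of doubly exponential growth.

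## 6. Application to Hilbert's irreducibility theorem

We use two classical facts.

1. Let $\Phi\in\mathbb Q[T,X]$ be irreducible and of positive degree in $X$. There are finitely many irreducible polynomials $\Psi\in\mathbb Q[T,Y]$ with $\deg_Y\Psi\ge2$ that have the following property. For all but finitely many $t\in\mathbb Q$, if $\Phi(t,X)$ is reducible, then some $\Psi(t,Y)$ has a rational root [18, Chap. 9, §1].

2. (Siegel's theorem.) Let $T$ be a nonconstant function on a smooth projective geometrically irreducible curve over $\mathbb Q$. If $T$ takes integer values at infinitely many rational points, then the curve has genus 0 and $T$ has at most two poles [18, Chap. 8].

The case of two poles is elementary.

**Lemma 9.** *Let $f\in\mathbb Q(z)$ have exactly two poles on $\mathbb P^1(\overline{\mathbb Q})$. Then $f$ takes the value $n!$ at a rational point for only $O(\log\log N)$ integers $n\le N$.*

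*Proof.* Both poles are defined over a field $L$ of degree at most 2. In a suitable coordinate $w$ over $L$, the function $f$ becomes
$$
g(w)=\sum_{i=-b}^a g_iw^i,\qquad a,b\ge1,\quad g_ag_{-b}\ne0 .
$$
If $w\in L^\times$ and $g(w)\in\mathbb Z$, then $w$ and $1/w$ have bounded denominators. So the fractional ideal $(w)$ belongs to a finite set. Unless $L$ is real quadratic, there are finitely many such $w$ and we are done.

Otherwise $w=w_0\varepsilon^j$, where $\varepsilon$ is a fundamental unit and $w_0$ belongs to a finite set. If $g(w)=n!$, then $|j|=O(n\log n)$. Moreover $v_2(w)$ is bounded, so some root $\xi$ of $g$ satisfies
$$
v_2(w-\xi)\ge\frac{v_2(n!)}{a+b}-O(1).
$$

Take two solutions $n<n'$ with the same $w_0$ and $\xi$, and with exponents $j,j'$. Then $j\ne j'$ and
$$
v_2(\varepsilon^{j-j'}-1)\ge\frac{v_2(n!)}{a+b}-O(1).
$$
On the other hand, choose $M\ge1$ with $v_2(\varepsilon^M-1)>1$. For every $i\ne0$,
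$$
v_2(\varepsilon^i-1)\le v_2(\varepsilon^{Mi}-1)=v_2(\varepsilon^M-1)+v_2(i)\le\log_2|i|+O(1).
$$
Hence $n=O(\log n')$. In particular $n'\ge n^2$ when $n$ is large. There are finitely many pairs $(w_0,\xi)$, so the lemma follows. ∎

**Theorem 3.** *Let $\Phi\in\mathbb Q[T,X]$ be irreducible and of positive degree in $X$. Then $\Phi(n!,X)$ is irreducible over $\mathbb Q$ for all but $O_\Phi((\log N)^3)$ integers $n\le N$.*

*Proof.* By the first fact, it suffices to count the $n\le N$ for which $\Psi(n!,Y)$ has a rational root, where $\Psi$ is irreducible and $\deg_Y\Psi\ge2$. We may assume that there are infinitely many such $n$. The curve $\Psi=0$ then has infinitely many rational points, so it is geometrically irreducible.

By Siegel's theorem, its smooth model is $\mathbb P^1$ over $\mathbb Q$, and $T=f(z)$ for a function $f\in\mathbb Q(z)$ with at most two poles. The degree of $f$ is $\deg_Y\Psi\ge2$. All but finitely many rational points of the curve come from rational values of $z$.

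If $f$ has two poles, apply Lemma 9. If it has one pole, that pole is rational and can be moved to infinity. Then $f$ is a polynomial of degree at least 2, and Theorem 1 applies. ∎
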